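\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nm}[1]{\|#1\|}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Blow-up for the supercritical Boussinesq equations]{Finite time blow-up for the 2D Boussinesq equations with slightly supercritical viscosity on the half-plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the unforced 2D Boussinesq equations on the half-plane with viscosity $(-\Delta)^{\alpha/2}$, a free-slip boundary, and no diffusion of the density. For every $\alpha<1$ sufficiently close to $1$, we prove that a fluid starting from rest with a smooth compactly supported density can blow up in finite time. At the critical exponent $\alpha=1$ all solutions in the same class are global, so this exponent is sharp. The proof shows that a 1D boundary layer model, of the kind proposed by Kiselev and Sarsam for porous media, governs the true 2D solution up to the singular time.
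\end{abstract}
\subjclass[2020]{35Q35, 35B44, 76D03}
\keywords{Boussinesq equations, supercritical dissipation, singularity formation}
\maketitle

\section{Introduction}

\subsection{Background and main results}

The 2D Boussinesq equations describe an incompressible fluid that is set in motion by variations of its density. On the half-plane $\Omega:=\R\times(0,\infty)$, with fractional viscosity and no diffusion of the density, they read
\begin{equation}\label{B}
\begin{cases}
\partial_t\rho+u\cdot\nabla\rho=0,\\
\partial_tu+u\cdot\nabla u+\Lambda^\alpha u=-\nabla p-(0,g\rho),\quad \dv u=0,\quad u_2|_{\partial\Omega}=0,\\
(\rho,u)|_{t=0}=(\rho_0,u_0).
\end{cases}
\end{equation}
Here $\rho$ is the deviation of the density from a constant, $g>0$, and $\Lambda:=(-\Delta)^{1/2}$. We always extend $u_1$ evenly, and $u_2$ and $\rho$ oddly, across $\partial\Omega$, and $\Lambda^\alpha$ acts on the extension. In other words, the viscous term is a power of the Stokes operator with the free-slip condition.

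In the whole plane, global regularity was proved for $\alpha=2$ by Chae \cite{C06} and by Hou and Li \cite{HL05}, and for the critical exponent $\alpha=1$ by Hmidi, Keraani, and Rousset \cite{HKR10}. Recent works \cite{SWXY26,LWXY26} treat subcritical and critical dissipation shared between $u$ and $\rho$. Without viscosity, Chen and Hou \cite{CH22} gave a computer-assisted proof of blow-up from smooth data in the presence of a boundary. Unforced blow-up has now also been announced for the related incompressible porous media (IPM) equation \cite{Zh26,D26}. It has been a long-standing question whether global regularity survives in the supercritical range $0<\alpha<1$. To our knowledge, no singularity was known for the unforced equations for any such $\alpha$, with or without a boundary.

Our starting point is the paper \cite{KS25} of Kiselev and Sarsam. They assume that a solution of IPM does not depend on $x_2$ in a layer along $\partial\Omega$, and obtain a closed equation for its boundary trace which resembles the C\'ordoba--C\'ordoba--Fontelos (CCF) equation \cite{CCF05}. Following \cite{CCF05,K10}, they then use the monotonicity of an even trace to derive a Riccati inequality for a singularly weighted integral. The boundary layer assumption in \cite{KS25} is a modeling hypothesis. We show that for \eqref{B} with $\alpha$ slightly below $1$, the flow itself maintains an approximate form of this assumption, so that the argument can be carried out for the 2D system.

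Several other earlier ideas enter. A dominant hyperbolic strain, accumulated over many scales near a boundary point, is the mechanism of Kiselev and \v{S}ver\'ak \cite{KS14}. The use of a small exponent to isolate this strain is due to Elgindi \cite{E21}. The results closest in spirit to ours are the boundary singularities for the generalized SQG equations in \cite{KRYZ16,Z23}, which are proved by barrier arguments. There the transported scalar produces strain with a favorable sign, whereas in \eqref{B} it is $\partial_1\rho$ that does so, and its sign is not preserved away from the boundary. To control inertia we use the modified vorticity of \cite{HKR10}.

We call data \emph{admissible} if $\rho_0$ is Lipschitz and compactly supported in $\overline\Omega$, and the extension of $u_0$ is divergence free and lies in $H^1\cap C^{1,3/4}(\R^2)$. A \emph{strong solution} on $[0,T)$ is a distributional solution that remains in this class, with norms bounded on compact time intervals. One should not expect much more regularity at $\partial\Omega$, since the extension of $\partial_1\rho$ jumps there. Section~\ref{sec3} contains the proof of the following result, whose second part adapts \cite{HKR10} to our setting.

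\begin{theorem}\label{thm1}
Let $0.99\le\alpha\le1$ and $g>0$. All admissible data generate a unique strong solution of \eqref{B} on a maximal interval $[0,T_*)$. If $\alpha=1$, then $T_*=\infty$.
\end{theorem}

Our main result, proved in Section~\ref{sec4}, is that global regularity fails as soon as $\alpha$ drops below~$1$.

\begin{theorem}\label{thm2}
There is $\eps_0>0$ with the following property. For every $\alpha\in(1-\eps_0,1)$ and $g>0$, there is $\rho_0\in C_c^\infty(\overline\Omega)$ such that the strong solution of \eqref{B} with $u_0=0$ has $T_*<\infty$. For $t$ close to $T_*$,
\begin{equation}\label{rate}
\frac{1}{(1-\alpha)(T_*-t)}\le-\partial_1u_1(0,0,t)\le\frac{3}{(1-\alpha)(T_*-t)}.
\end{equation}
Moreover, $\nm{\rho(\cdot,0,t)}_{C^\beta(\R)}\to\infty$ as $t\to T_*$ for every $\beta\in(1-\alpha,1]$.
\end{theorem}

\begin{remark}
The constant $\eps_0$ given by the proof is very small, and we do not cover all $\alpha\in(0,1)$. The boundary is also essential to our argument. On $\R^2$, Theorem~\ref{thm2} gives blow-up for a piecewise smooth density with a jump along a line. It does not decide the case of smooth data on $\R^2$.
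\end{remark}

\subsection{Notation}

Throughout, $\eps:=1-\alpha\in[0,1/100]$, $\nabla^\perp:=(-\partial_2,\partial_1)$, $\omega:=\curl u$, and $e_1:=(1,0)$. The norms $\nm{f}_p$, the H\"older seminorms $[f]_a$, and all convolutions are taken on $\R^2$. The exceptions are $\nabla\rho$ and the trace $\rho(\cdot,0,t)$, which refer to the restriction of $\rho$ to $\Omega$. For $j\ge0$, we write $f_j=P_jf$ for the Littlewood--Paley projection to frequencies of size $2^j$. We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$. In Section~\ref{sec3} the constant $C$ may depend on $\alpha$. In Sections~\ref{sec2} and~\ref{sec4} it is absolute.

\section{The boundary layer velocity and its relation to the CCF equation}\label{sec2}

\subsection{Splitting the velocity}

Let $\Gamma(x):=-|x|^\alpha/(4\alpha)$. Then $-\Delta\Gamma=\frac\alpha4|x|^{\alpha-2}$ is a positive multiple of the kernel of $\Lambda^{-\alpha}$. Multiplying $\rho$ by a constant, we may assume that $g$ equals this multiple. The \emph{Stokes velocity}
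\[
v:=\nabla^\perp\Gamma*\partial_1\rho,\qquad \curl v=-g\Lambda^{-\alpha}\partial_1\rho,
\]
solves the second equation of \eqref{B} with the inertial terms removed.

The distributional $x_2$-derivative of the extended density consists of the measure $2\rho(x_1,0)\,dx_1$ on $\partial\Omega$ and the even extension $h$ of $\partial_2\rho|_\Omega$. Hence, if $\rho$ is even in $x_1$, we have $v_1=v^b+v^i$, where
\begin{equation}\label{split}
v^b(x):=\frac1{2\alpha}\int_0^\infty\big(|x-ze_1|^\alpha-|x+ze_1|^\alpha\big)\,\partial_z\rho(z,0)\,dz,\qquad v^i:=-\partial_1\Gamma*h.
\end{equation}
The boundary layer assumption of \cite{KS25}, for a layer of infinite height, amounts to discarding $v^i$.

\subsection{Properties of the kernels}

Differentiating \eqref{split} gives, for $y>0$,
\begin{equation}\label{vb}
-\partial_1v^b(y,0)=\int_0^\infty k(y/z)\,z^{-\eps}\partial_z\rho(z,0)\,dz,\qquad
k(\tau):=\frac{(1+\tau)^{-\eps}+\sgn(1-\tau)|1-\tau|^{-\eps}}2.
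\end{equation}
For small $\eps$ the kernel $k$ is close to a step function. Indeed, the mean value theorem shows that
\begin{equation}\label{step}
|k(\tau)-\mathbf 1_{(0,1)}(\tau)|\lesssim\eps
\begin{cases}
|1-\tau|^{-1/2}&\text{if }1/2<\tau<2,\\
\min\{\tau,1/\tau\}&\text{otherwise}.
\end{cases}
\end{equation}
For the interior contribution we use a standard estimate of Morrey type.

\begin{lemma}\label{morrey}
Let $f$ be bounded with compact support, $x,x'\in\R^2$, and $b\in\{1/4,3/4\}$. Suppose that $\int_B|f|\le A\lambda^{1+\eps+b}$ for every ball $B$, of any radius $\lambda$, centered at $x$ or $x'$. Then
\[
|\nabla^2\Gamma*f(x)-\nabla^2\Gamma*f(x')|\lesssim A|x-x'|^b.
\]
\end{lemma}

\begin{proof}
Put $d:=|x-x'|$. We have $|\nabla^2\Gamma(\xi)|\lesssim|\xi|^{-1-\eps}$ and $|\nabla^3\Gamma(\xi)|\lesssim|\xi|^{-2-\eps}$. On $B(x,2d)$ we estimate the two integrals separately, and outside this ball we use the mean value theorem. The result is a multiple of $A\sum_{\lambda\le4d}\lambda^b+Ad\sum_{\lambda\ge d}\lambda^{b-1}$, where $\lambda$ runs over $2^{\mathbb Z}d$.
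\end{proof}

\subsection{Relation to CCF}

This subsection is motivation only. Discarding $u-v$ and $v^i$ leaves a transport equation for the trace $\theta$ whose velocity is a multiple of $\Lambda^{-\alpha}H\theta$, where $H$ is the Hilbert transform. For $\alpha=0$ this is the CCF equation, and for $0<\alpha<1$ blow-up was proved in \cite{DL14,SV16}. By \eqref{step}, the compression rate at $y$ is close to
\[
\nu(y)=\int_y^\infty w(z)\,\frac{dz}z,\qquad w(y)=y^{1-\eps}\partial_y\theta.
\]
If particles move according to $\dot y=-y\nu$, a law of the type used in \cite{CKY15}, then along their paths
\[
\dot\nu=\tfrac\eps2\nu^2,\qquad \dot w=\eps\nu w-w^2.
\]
The first equation gives blow-up. Together, the two equations keep $w/\nu$ of size at most $\eps$. Now $w$ is the rate at which the 2D flow bends the level sets of $\rho$, while $\nu$ is the rate at which it aligns them with the vertical. So we expect $\partial_2\rho$ to stay small, which is the boundary layer assumption.

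\section{Local well-posedness and the critical case}\label{sec3}

A strong solution is Lipschitz in time with values in $L^2$. It conserves every $\nm{\rho}_p$ and satisfies $\nm{u(t)}_2\le\nm{u_0}_2+gt\nm{\rho_0}_2$. By interpolation, $u$ is continuous in time with values in $C^1$. We begin with uniqueness.

\begin{lemma}\label{unique}
Two strong solutions with the same data coincide.
\end{lemma}

\begin{proof}
Let $(\rho,u)$ be one of them and $(\tilde\rho,\tilde u)$ their difference. Since the velocities are divergence free and tangent to $\partial\Omega$,
\[
\frac d{dt}\big(\nm{\tilde\rho}_2^2+\nm{\tilde u}_2^2\big)\lesssim\big(1+\nm{\nabla u}_\infty+\nm{\nabla\rho}_\infty\big)\big(\nm{\tilde\rho}_2^2+\nm{\tilde u}_2^2\big).
\]
The claim follows from Gr\"onwall's inequality.
\end{proof}

Following \cite{HKR10}, we set $G:=\curl(u-v)=\omega+g\Lambda^{-\alpha}\partial_1\rho$.

\begin{lemma}\label{freq}
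There is $c>0$ such that, for $j\ge0$, $a,b\in(0,1]$, and almost every time,
\begin{align}
\Big(\frac d{dt}+c2^{j\alpha}\Big)\nm{\omega_j}_\infty&\le C\big(\nm{\nabla u}_\infty^2+\nm{\partial_1\rho}_\infty\big),\label{om}\\
\Big(\frac d{dt}+c2^{j\alpha}\Big)\nm{G_j}_\infty&\le C[u]_a\big(2^{j(2-a-b)}[u]_b+2^{j(1+\eps-a)}\nm\rho_\infty\big).\label{G}
\end{align}
\end{lemma}

\begin{proof}
For a Schwartz function $\phi$, incompressibility gives, as in \cite{CET94},
\[
\big(u\cdot\nabla(\phi*f)-\phi*\dv(uf)\big)(x)=\int\nabla\phi(\xi)\cdot\big(u(x)-u(x-\xi)\big)\big(f(x-\xi)-f(x)\big)\,d\xi.
\]
We apply this with $f=u$ and the kernel of $P_j\curl$, and with $f=\rho$ and the kernel of $gP_j\Lambda^{-\alpha}\partial_1$. The resulting commutators obey $|\mathcal C_1|\lesssim2^{j(2-a-b)}[u]_a[u]_b$ and $|\mathcal C_2|\lesssim2^{j(1+\eps-a)}[u]_a\nm\rho_\infty$, and
\[
(\partial_t+u\cdot\nabla+\Lambda^\alpha)\omega_j=\mathcal C_1-g\partial_1P_j\rho,\qquad(\partial_t+u\cdot\nabla+\Lambda^\alpha)G_j=\mathcal C_1+\mathcal C_2.
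\]
We evaluate these equations at points of maximal modulus and use the frequency localized maximum principle of \cite{WZ11}, whose proof we recall. Let $f$ be one of $\pm\omega_j,\pm G_j$, with $f(x_0)=\nm f_\infty$. Take a Schwartz function $\psi$ of integral one whose Fourier transform is supported near zero, and put $\psi^j(\xi):=4^j\psi(2^j\xi)$. Then $\psi^j*f=0$ and $|\psi^j(\xi)|\lesssim2^{-j\alpha}|\xi|^{-2-\alpha}$, so
\[
f(x_0)=\int\psi^j(\xi)\big(f(x_0)-f(x_0-\xi)\big)\,d\xi\le C2^{-j\alpha}\Lambda^\alpha f(x_0).\qedhere
\]
\end{proof}

Local existence follows from \eqref{om}. Put $Z:=\nm u_{C^{1,3/4}}+\nm{\nabla\rho}_\infty$. Since $2^{3j/4}e^{-c2^{j\alpha}t}\lesssim t^{-4/5}$ for $t\le1$, and $\nm{\nabla\rho}_\infty$ grows at most at the relative rate $\nm{\nabla u}_\infty$, we have for $t\le1$
\[
Z(t)\lesssim Z(0)+\nm{u_0}_2+\nm{\rho_0}_2+\int_0^t(t-\tau)^{-4/5}\big(Z+Z^2\big)(\tau)\,d\tau.
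\]
This bounds $Z$ for a time depending only on $Z(0)$, $\nm{u_0}_2$, and $\nm{\rho_0}_2$. Also, $\frac d{dt}\nm\omega_2\le g\nm{\partial_1\rho}_2$, and the support of $\rho$ has constant area. Now convolve $u_0$ and the force $(0,g\rho)$ with a radial mollifier. The regularized system has the same reflection symmetry, and its force is bounded in every $H^n$. The usual energy method \cite[Chapter 3]{MB02} gives a solution whose velocity is smooth for as long as $\nabla u$ is bounded. The estimates above are uniform in the mollification, so the Arzel\`a--Ascoli theorem yields a strong solution of \eqref{B}. It can be continued as long as $Z$ is bounded.

Next, put $U(t):=\nm{u(t)}_{C^{19/20}}$. Since $\nm{\omega_j-G_j}_\infty\lesssim2^{j\eps}\nm\rho_\infty$, and by \eqref{G} with $a=b=19/20$,
\begin{gather}
U\lesssim\nm u_2+\nm\rho_\infty+\sup_j2^{-j/20}\nm{G_j}_\infty,\label{U}\\
\nm{G_j(t)}_\infty\lesssim e^{-c2^{j\alpha}t}\nm{G_j(0)}_\infty+2^{j/10}\min\{t,2^{-j\alpha}\}\Big(\nm{\rho_0}_\infty+\sup_{[0,t]}U\Big)^2.\label{G2}
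\end{gather}
These bounds show that inertia is a regular perturbation, however steep $\rho$ may be.

\begin{lemma}\label{inertia}
Let $u_0=0$. There are $t_0\in(0,1]$ and $K_0$, depending only on $\alpha$ and on an upper bound for $\nm{\rho_0}_1+\nm{\rho_0}_\infty$, such that $K_0t_0\le1$ and
\[
U(t)\le K_0,\qquad\nm{(u-v)(t)}_{C^{1,3/4}}\le K_0t^{-4/5}\qquad\text{for }0<t<\min\{t_0,T_*\}.
\]
\end{lemma}

\begin{proof}
In this proof constants may depend on the stated bound. We have $\nm{G_j(0)}_\infty\lesssim2^{j\eps}$, so \eqref{U} and \eqref{G2} give $U(t)\lesssim1+t^{1/2}(1+\sup_{[0,t]}U)^2$. By continuity, $U\lesssim1$ for a uniform time. Then \eqref{G2} gives $2^{3j/4}\nm{G_j(t)}_\infty\lesssim t^{-(3/4+\eps)/\alpha}+1\lesssim t^{-4/5}$. This controls the high frequencies of the divergence free field $u-v$. The low frequencies are controlled by $U$ and by $\nm v_\infty\lesssim\nm\rho_1+\nm\rho_\infty$. Finally we decrease $t_0$ so that $K_0t_0\le1$.
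\end{proof}

We also obtain a continuation criterion of Beale--Kato--Majda type.

\begin{lemma}\label{bkm}
If $T_*<\infty$, then $U$ and $\mathcal H:=\sup_{x,\,z\ne0}|z|^{-\eps}|\rho(x+ze_1)-\rho(x)|$ cannot both be bounded on $[0,T_*)$.
\end{lemma}

\begin{proof}
Suppose they are, and let constants depend on the solution. By \eqref{G2}, $\nm{G_j}_\infty\lesssim2^{-3j/4}$. The kernel of $P_j\Lambda^{-\alpha}\partial_1$ has zero integral on each horizontal line, so
\[
\nm{\omega_j-G_j}_\infty\lesssim\min\{\mathcal H,\,2^{-j\alpha}\nm{\nabla\rho}_\infty\}.
\]
Summing over $j$ gives $\nm{\nabla u}_\infty\lesssim\log(e+\nm{\nabla\rho}_\infty)$. By Gr\"onwall's inequality $\nabla\rho$ is bounded. Then $\nm{\omega_j}_\infty\lesssim2^{-3j/4}$, so $Z$ is bounded, which contradicts the maximality of $T_*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
It remains to exclude $T_*<\infty$ when $\alpha=1$. In this case $\mathcal H\le2\nm{\rho_0}_\infty$, so it suffices to bound $U$. Constants may depend on the data and on $T_*$. With $\mathcal R:=g\Lambda^{-1}\partial_1$, we have
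\[
(\partial_t+u\cdot\nabla+\Lambda)G=-\dv([\mathcal R,u]\rho).
\]
Write $P_j[\mathcal R,u]\rho=[P_j\mathcal R,u]\rho-[P_j,u]\mathcal R\rho$. The Gagliardo--Nirenberg inequality gives $\nm{u(\cdot-\xi)-u}_{8/3}\lesssim|\xi|^{3/4}\nm{\nabla u}_2$, so both terms are $O(2^{-3j/4}\nm{\nabla u}_2\nm\rho_8)$ in $L^2$. Also $\nm{[\mathcal R,u]\rho}_2\lesssim\nm u_4\nm\rho_4$. Hence $\nm{[\mathcal R,u]\rho}_{H^{1/2}}\lesssim1+\nm G_2$. As in \cite{HKR10}, the energy estimate now gives
\[
\frac d{dt}\nm G_2^2+\nm G_{\dot H^{1/2}}^2\le C(1+\nm G_2^2).
\]
Thus $[u]_{1/2}\lesssim\nm\omega_4\lesssim1+\nm G_{\dot H^{1/2}}$ belongs to $L^2(0,T_*)$. We integrate \eqref{G} from a time $t_1$, with $a=19/20$ and $b=1/2$, and use \eqref{U} and the Cauchy--Schwarz inequality. For $t_1<t<T_*$, this yields
\[
\sup_{[t_1,t]}U\lesssim1+U(t_1)+\Big(\nm{[u]_{1/2}}_{L^2(t_1,T_*)}+T_*-t_1\Big)\sup_{[t_1,t]}U.
\]
If $t_1$ is close to $T_*$, the last term can be absorbed.
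\end{proof}

\section{Finite time blow-up for smooth data}\label{sec4}

From now on $\eps>0$ is sufficiently small and $\delta:=\sqrt\eps$. Fix a smooth function $F$ with $0\le F'\le1$, $F'=1$ on $(-\infty,2]$, and $F=0$ on $[3,\infty)$. For $0<\ell\le1$, we take $u_0=0$ and
\[
\rho_0(x):=F(\theta_0(q)),\qquad\theta_0(y):=(\ell^2+y^2)^{\eps/4},\qquad q:=\sqrt{x_1^2+\eps^8x_2^2}.
\]
Then $\rho_0\in C_c^\infty(\overline\Omega)$ and $|\rho_0|\le3$. Its support lies in $\{|x|\le R-1\}$, where $R:=1+\eps^{-4}3^{2/\eps}$. So Lemma~\ref{inertia} applies with $t_0$ and $K_0$ independent of $\ell$. Up to time $t_0$, no particle moves by more than $1$. By Lemma~\ref{unique}, $\rho$ and $u_2$ are even in $x_1$ and $u_1$ is odd in $x_1$. We therefore work in the invariant quadrant $x_1,x_2>0$, where we put
\[
r:=|x|,\quad s:=\frac{x_1}r,\quad S:=-\partial_1u_1,\quad\mu:=-\frac{u_1}{x_1},\quad m_i:=x_1^{1-\eps}\partial_i\rho\quad(i=1,2).
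\]
On the boundary we abbreviate $S(y):=S(y,0)$ and $\mu(y):=\mu(y,0)$.

Let $D:=\partial_t+u_1(y,0,t)\partial_y$, and let $\theta$ solve $D\theta=0$ for $y>0$ with data $\theta_0$. Then $\rho(y,0,t)=F(\theta(y,t))$, and $\partial_y\theta>0$ because the boundary flow is an increasing $C^1$ diffeomorphism. We define the positive quantities
\begin{gather*}
w:=y^{1-\eps}\partial_y\theta,\qquad I:=\int_0^yw\,\frac{dz}z,\qquad\nu:=\int_y^\infty w\,\frac{dz}z,\qquad J(t):=I+\nu,\\
\chi:=\frac I{I+\eps\nu},\qquad E:=\eps\nu\chi^{1/120},\qquad Y:=\frac wI+\frac w{\eps\nu}.
\end{gather*}
The quantity $J=\eps\int_0^\infty(\theta(y)-\theta(0))y^{-1-\eps}\,dy$ is the weighted integral of \cite{CCF05,KS25}, and $E$ will serve as a slowly varying majorant of $w$. Directly from the definitions,
\begin{gather}
w=Y\eps\nu\chi=YI(1-\chi),\label{alg}\\
D\log\partial_y\theta=S,\qquad D\log w=S-(1-\eps)\mu,\qquad\frac d{dt}\int_y^{y'}w\,\frac{dz}z=\eps\int_y^{y'}\mu w\,\frac{dz}z.\label{lag}
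\end{gather}
In the last identity $0\le y<y'\le\infty$ move with the flow. It holds because $w\,dz/z=z^{-\eps}d\theta$.

\begin{lemma}\label{data}
At $t=0$ we have $J\ge\frac12\ell^{-\eps/2}$ and
\[
\tfrac14\le Y\le\tfrac52,\qquad|m_1|\le\min\{w(x_1),5E(r)\},\qquad|m_2|\le5\eps E(r)s^{3/4}.
\]
Moreover, for $t<\min\{t_0,T_*\}$,
\begin{equation}\label{cut}
\int_0^\infty(1-F'(\theta))\,w\,\frac{dz}z\le2.
\end{equation}
\end{lemma}

\begin{proof}
At $t=0$ we have $w=\frac\eps2y^{2-\eps}(\ell^2+y^2)^{\eps/4-1}$, so $-\eps/2\le y\partial_y\log w\le2$. Hence $I\ge w/2$ and $\eps\nu\ge2w$, which gives $Y\le5/2$. For $y\le\ell$ we have $y\partial_y\log w\ge1/2$, so $w/I\ge1/2$. For $y\ge\ell$, both $2w/\eps$ and $\nu$ lie between $\frac12y^{-\eps/2}$ and $y^{-\eps/2}$. This proves the claims on $Y$ and $J$.

Since $\theta_0'(y)/y$ decreases, $|m_1|\le w(x_1)$. Since $\max\{x_1,\eps^4r\}\le q\le r$, we also have
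\[
|m_1|\le w(q),\qquad|m_2|\le\eps^4w(q)(x_1/q)^{3/4}\le\eps w(q)s^{3/4},\qquad w(q)\le\eps^{-2\eps}w(r)\le5E(r).
\]
Finally, only particles that start at points $y\ge2$ contribute to \eqref{cut}, and such a particle stays to the right of $y/2$. So the integral is at most $2^\eps\nu(2,0)\le2$.
\end{proof}

We collect the effects of inertia and of the cutoff $F$ in the functions
\[
K(t):=(2+K_0)R\,t^{-4/5},\qquad\kappa(t):=\frac1\eps\int_0^tK(\tau)\,d\tau.
\]
By Lemma~\ref{inertia},
\begin{equation}\label{K}
2\le K,\qquad\nm{\nabla(u-v)}_\infty\le K,\qquad R^{3/4}[\nabla(u-v)]_{3/4}\le K.
\end{equation}
Put $T_0:=4/(\eps J(0))$ and $T_1:=\min\{T_0,T_*\}$. Since $K$ does not depend on $\ell$, we can fix $\ell$ so small that
\begin{equation}\label{ell}
T_0\le t_0,\qquad\kappa(T_0)\le\eps.
\end{equation}
Finally, we fix absolute constants $c_0\in(0,1/16]$, $L$, and $C_1$ such that
\begin{equation}\label{c0}
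\int_0^1\min\{8c_0\tau^{-20},6\tau^{-1/2}\}\,d\tau\le\frac12,\qquad L:=\frac{40}{c_0},\qquad C_1:=100e^L.
\end{equation}
The next proposition is the heart of the paper. Its bound on $m_2$ is our rigorous form of the boundary layer assumption.

\begin{proposition}\label{key}
If $\eps$ is sufficiently small, then for $0<t<T_1$,
\begin{gather}
c_0\le Y\le6,\qquad|m_1|\le C_1E(r),\qquad|m_2|\le\delta E(r)s^{3/4},\label{H}\\
|S(y)-\nu(y)|+|\mu(y)-\nu(y)|\lesssim\delta\nu(y)+K.\label{law}
\end{gather}
\end{proposition}

We postpone its proof and first deduce the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm2}]
Since $w\,dz/z=-d\nu$, we have $\int_0^\infty\nu w\,dz/z=J^2/2$. As $w>0$, \eqref{lag} and \eqref{law} give
\begin{equation}\label{ric}
J'=\frac\eps2\big(1+O(\delta)\big)J^2+O(\eps KJ).
\end{equation}
Hence $(e^{-\kappa}/J)'\le-\eps/3$ on $(0,T_1)$. This forces $T_1\le3/(\eps J(0))<T_0$, and so $T_*=T_1<\infty$.

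By \eqref{H}, $|\partial_1\rho|\le C_1\eps J|x_1|^{\eps-1}$, and thus $\mathcal H\le2C_1J$. Lemmas~\ref{inertia} and~\ref{bkm} imply that $J$ is unbounded. Since $e^\kappa J$ increases, $J\to\infty$ as $t\to T_*$. As $K$ is bounded near $T_*$, \eqref{ric} then gives $J=(2+O(\delta))/(\eps(T_*-t))$ for $t$ close to $T_*$. Letting $y\to0$ in \eqref{law} proves \eqref{rate}. Lastly, \eqref{cut} and integration by parts give
\[
J\le2+\eps\int_0^\infty\frac{\rho(y,0,t)-\rho(0,0,t)}{y^{1+\eps}}\,dy\le2+C_{\beta,\eps}\nm{\rho(\cdot,0,t)}_{C^\beta}
\]
for every $\beta\in(\eps,1]$.
\end{proof}

We prove Proposition~\ref{key} by a continuity argument. \emph{In Lemmas~\ref{env}--\ref{interior} we assume that \eqref{H} holds on $[0,T]$ for some $T<T_1$, and we work on this interval.} We first record the properties of $E$.

\begin{lemma}\label{env}
We have $w\le6E\le6\eps\nu$ and
\begin{gather}
-6\eps\le y\partial_y\log\nu\le0,\qquad c_0(1-\chi)^2\le y\partial_y\log\chi\le6,\qquad-6\eps\le y\partial_y\log E\le\tfrac1{20},\label{slow}\\
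\int_y^\infty E\,\frac{dz}z\lesssim\nu(y),\qquad(1-\chi(y))\int_0^yE\,\frac{dz}z\lesssim E(y).\label{sum}
\end{gather}
\end{lemma}

\begin{proof}
The pointwise bounds follow from \eqref{alg} and the identities $y\partial_y\nu=-w$ and $y\partial_y\log\chi=(1-\chi)(w/I+w/\nu)$. On the set $\{\chi\ge1/2\}$ we have $E\lesssim w$, so this set contributes $O(\nu(y))$ and $O(I(y))$ to the two integrals in \eqref{sum}. On its complement we have $dz/z\lesssim d\chi/\chi$, so the contributions are $O(\eps\nu(y))$ and $O(\eps J\chi(y)^{1/120})$. It remains to note that $(1-\chi)I=\eps\nu\chi\le E$ and $(1-\chi)J\le2\nu$.
\end{proof}

In particular, $E(z)\le E(y)\max\{y/z,z/y\}^{1/20}$, which we use without comment. To state the velocity estimates, we put
\[
\bar w(y):=\frac1y\int_0^yw\,dz,\qquad M:=\nu(r)+\frac K\eps,
\]
so that $0<\bar w\lesssim E$ and $E(r)+K\le\eps M$.

\begin{lemma}\label{vel}
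Estimate \eqref{law} holds, and for $0<z\le y$,
\begin{gather}
|(S-\nu)(z)-(S-\nu)(y)|\lesssim\delta\int_{z/2}^yE(\tau)\,\frac{d\tau}\tau+K,\label{osc}\\
\mu(y)-S(y)=\bar w(y)+O(\delta E(y)+K).\label{damp}
\end{gather}
If $x$ is in the quadrant with $r\le R$, and $x'$ is in the closed quadrant with $r/4\le|x'|\le4r$, then
\begin{gather}
|\nabla u_1(x)-\nabla u_1(x')|\lesssim\eps M\big(|x-x'|/r\big)^{3/4},\label{hol}\\
|\partial_2u_1(x)|+|S(x)-\mu(x)|\lesssim\eps Ms^{3/4},\label{shear}\\
|S(x)-\nu(r)|+|\mu(x)-\nu(r)|+|u_2(x)/x_2-\nu(r)|\lesssim\delta\nu(r)+K,\label{strain}\\
s^{3/4}|\partial_1u_2(x)|\lesssim M\min\{x_1/x_2,x_2/x_1\}^{1/4}.\label{cross}
\end{gather}
\end{lemma}

\begin{proof}
Let $x,x'$ lie in the closed quadrant, with $r>0$ arbitrary and $r/4\le|x'|\le4r$, and put $d:=|x-x'|$. We first claim that
\begin{equation}\label{two}
|\nabla v^i(x)-\nabla v^i(x')|\lesssim\delta E(r)(d/r)^{3/4},\qquad|\nabla v^b(x)-\nabla v^b(x')|\lesssim E(r)(d/r)^{3/4}.
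\end{equation}
By \eqref{H}, $|h(\xi)|\le\delta E(|\xi|)|\xi_1|^{\eps-1/4}|\xi|^{-3/4}$. Consider a ball of radius $\lambda$ centered at $x$ or $x'$. The integral of $|h|$ over it is $O(\delta E(r)r^{-3/4}\lambda^{7/4+\eps})$ if $\lambda\le r/8$. For $\lambda>r/8$ it is $O(\delta E(\lambda)\lambda^{1+\eps})$, which implies the same bound. Lemma~\ref{morrey} gives the first claim.

For the second claim we use \eqref{split} and $|\partial_z\rho(z,0)|\le6E(z)z^{\eps-1}$. On the segment from $x$ to $x'$, the distance to the origin lies between $r/6$ and $4r$. There the second derivatives of the kernel in \eqref{split} are $O(zr^{-2-\eps})$ for $z\le r/12$, and $O(z^{-1-\eps})$ for $z\ge8r$. These two ranges contribute $O(E(r)d/r)$. In the remaining range we integrate the inequality
\[
|\nabla\Gamma(x\pm ze_1)-\nabla\Gamma(x'\pm ze_1)|\lesssim d^{3/4}\big(|x_1\pm z|^{-3/4-\eps}+|x_1'\pm z|^{-3/4-\eps}\big).
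\]
This proves \eqref{two}.

On the boundary, \eqref{vb}, \eqref{step}, \eqref{cut}, and \eqref{K} give
\[
S(y)=\nu(y)-\partial_1v^i(y,0)+O(\eps E(y)+K).
\]
Summing the first bound of \eqref{two} over dyadic scales yields \eqref{osc}. Since $\nabla v^i$ vanishes at infinity, the same summation and \eqref{sum} yield \eqref{law} for $S$. Now $\mu(y)$ is the average of $S$ over $(0,y)$, and the average of $\nu-\nu(y)$ over this interval is $\bar w(y)$. So \eqref{osc} implies \eqref{damp}, and hence \eqref{law} for $\mu$.

In the interior, \eqref{hol} follows from \eqref{two} and \eqref{K}. Taking $x'=(0,r)$, where $\partial_2u_1$ vanishes, bounds the first term of \eqref{shear}. Summing \eqref{two} over dyadic scales gives
\[
|S(\xi)-S(x)|\lesssim E(r)(r/|\xi|)^{1/20}+K
\]
for $\xi$ in the quadrant with $|\xi|\le r$. The quantities $\mu(x)$ and $u_2(x)/x_2$ are the averages of $S(\tau x_1,x_2)$ and $S(x_1,\tau x_2)$ over $\tau\in(0,1)$. Hence both equal $S(x)+O(\eps M)$. If $s\le1/2$, applying \eqref{hol} in the first average gains the factor $s^{3/4}$. This proves \eqref{shear}. Comparing $S(x)$ with $S(r,0)$ then proves \eqref{strain}.

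It remains to prove \eqref{cross}. By \eqref{H}, $|\partial_1\rho(\xi)|\lesssim\eps\nu(|\xi|)|\xi_1|^{\eps-1}$. Consider a ball of radius $\lambda$ centered at $x$ or $(x_1,0)$. If $\lambda\le x_1/2$, the integral of $|\partial_1\rho|$ over it is $O(\nu(x_1)x_1^{\eps-1}\lambda^2)$. If $\lambda>x_1/2$, it is $O(\nu(x_1)\lambda^{1+\eps})$, because
\[
\nu(|\xi|)\le\nu(x_1)\big(1+(x_1/|\xi_2|)^{1/2}\big),\qquad\int_0^{3\lambda}\eps\xi_1^{\eps-1}\,d\xi_1=(3\lambda)^\eps.
\]
Since $\partial_1v_2=\partial_1^2\Gamma*\partial_1\rho$ vanishes on $\partial\Omega$, Lemma~\ref{morrey} with $b=1/4$ gives
\[
|\partial_1v_2(x)|\lesssim\nu(x_1)(x_2/x_1)^{1/4}\le\nu(r)s^{-6\eps}(x_2/x_1)^{1/4}.
\]
Also $|\partial_1(u_2-v_2)(x)|\le K(x_2/r)^{3/4}$ by \eqref{K}. These two bounds imply \eqref{cross}.
\end{proof}

We can now improve the first bound in \eqref{H}. The monotonicity of the trace is essential here, since it makes $\bar w$ a damping term.

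\begin{lemma}\label{bdry}
With $Q:=I/\nu$, we have
\begin{equation}\label{rates}
D\log\nu=\frac\eps2\big(1+O(\delta)\big)\nu+O(\eps K),\qquad D\log Q\ge\frac\eps3J-CK,\qquad D\log E\ge-CK.
\end{equation}
Moreover, $2c_0\le Y\le5$.
\end{lemma}

\begin{proof}
The computation leading to \eqref{ric}, applied on $(y,\infty)$ and on $(0,y)$, gives the first formula and $D\log I=\frac\eps2(1+O(\delta))(J+\nu)+O(\eps K)$. The rest of \eqref{rates} follows, since $\chi=Q/(Q+\eps)$.

In particular, $D\log(e^\kappa Q)\ge\eps J/3$. We may therefore use $e^\kappa Q$ as the variable of integration along a boundary trajectory. Since $\nu=J/(1+Q)$ and $0\le\kappa\le\eps$, we obtain
\[
\int_0^TE\,dt\lesssim\int_0^\infty\frac1{1+\tau}\Big(\frac\tau{\tau+\eps}\Big)^{1/120}\frac{d\tau}\tau\lesssim\log\frac1\eps.
\]
Together with \eqref{ell}, this shows that along every boundary trajectory
\begin{equation}\label{small}
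\int_0^T(\delta E+K)\,dt=o(1).
\end{equation}
Here and below, $o(1)$ stands for $O(\sqrt\eps\log(1/\eps))$.

Next we compare $w$ at nearby points. Let $y<y'$ be two boundary trajectories, put $d:=\log(y'/y)$, and suppose $d(t)\le1$ at some time $t\le T$. As long as $d\le2$, \eqref{damp} gives
\[
\dot d=\int_y^{y'}(\mu-S)\,\frac{dz}z\ge-C(\delta E(y)+K).
\]
Going backward in time and using \eqref{small}, we find that $d\le d(t)+o(1)<2$ on $[0,t]$. Put $N:=\nu(y)-\nu(y')$, so that $0<N\le6\eps\nu(y)d$. By \eqref{lag} and \eqref{law}, $\frac d{dt}\log N=\eps(1+O(\delta))\nu(y)+O(\eps K)$. With \eqref{rates}, this gives
\[
\frac d{dt}\frac N{\nu(y)}\ge\frac\eps3N-C\eps K,\qquad\text{and so}\qquad0\le\int_0^tN\le18d(t)+o(1).
\]
By \eqref{lag} and \eqref{osc},
\[
\frac d{dt}\log\frac{\partial_y\theta(y)}{\partial_y\theta(y')}=N+O(\delta E(y)+K).
\]
At time zero this logarithm has modulus at most $d(0)$, because $|y\theta_0''|\le\theta_0'$. Hence at time $t$ we have $\frac12e^{-2d}\le w(y)/w(y')\le2e^{19d}$. Iterating the upper bound, we conclude that for every $y>0$,
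\begin{equation}\label{harn}
w(\tau y)\ge\tfrac12\tau^2w(y)\quad(\tfrac12\le\tau\le1),\qquad w(\tau y)\le2\tau^{-20}w(y)\quad(0<\tau\le1).
\end{equation}

Finally, by \eqref{alg} and \eqref{lag},
\[
D\log Y=S-\mu+(1-\chi)(\eps\mu-D\log I)+\chi(\eps\mu-D\log\nu).
\]
Here $D\log I$ is an average of $\eps\mu$ over $(0,y)$. By \eqref{osc} and $w\le6E$, the oscillation of $S$ on $(0,y]$ is $O(\int_0^yE\,dz/z+K)$, and the same is then true of $\mu$. So the term containing $I$ is $O(\eps E+K)$ by \eqref{sum}. Using \eqref{damp}, \eqref{law}, and \eqref{rates} for the other terms, we arrive at
\[
D\log Y=\tfrac12\eps\nu\chi-\bar w+O(\delta E+K).
\]
If $Y\ge4$, then \eqref{harn} gives $\bar w\ge w/8\ge\frac12\eps\nu\chi$. Suppose instead that $Y\le4c_0$. Since $\chi$ increases in $y$, \eqref{alg} and \eqref{slow} give $w(\tau y)\le6\tau^{-1/2}\eps\nu(y)\chi(y)$ for $\tau\le1$. Together with \eqref{harn} and \eqref{c0}, this gives $\bar w\le\frac12\eps\nu\chi$. Initially $4c_0\le Y\le4$. By \eqref{small}, $Y$ can therefore leave this range only by a factor $1+o(1)$.
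\end{proof}

The other two bounds in \eqref{H} are improved by the strain.

\begin{lemma}\label{interior}
We have $|m_1|\le\frac12C_1E(r)$ and $|m_2|\le\frac12\delta E(r)s^{3/4}$.
\end{lemma}

\begin{proof}
It suffices to follow a trajectory $x(t)$ in the quadrant that starts in the support of $\rho_0$, so that $r\le R$. Put $\zeta:=e^\kappa x_2/x_1$ and $A:=S-(1-\eps)\mu$. By \eqref{strain} and \eqref{shear},
\begin{equation}\label{zeta}
\dot\zeta\ge\tfrac12M\zeta,\qquad|A|\lesssim\eps M.
\end{equation}
Differentiating the transport equation gives
\[
\dot m_1=Am_1+f_1,\qquad\dot m_2=-\big(S+(1-\eps)\mu\big)m_2+f_2,
\]
where $f_1:=-m_2\partial_1u_2$ and $f_2:=-m_1\partial_2u_1$. By \eqref{H}, \eqref{cross}, and \eqref{shear},
\begin{equation}\label{force}
|f_1|\lesssim\delta ME(r)\min\{\zeta,1/\zeta\}^{1/4},\qquad|f_2|\lesssim\eps ME(r)s^{3/4}.
\end{equation}
We bound $|m_1|$ and $|m_2|$ by supersolutions of these two scalar equations.

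\emph{The bound on $m_2$.} Let $B:=\frac\delta4e^\kappa E(r)s^{3/4}$. By \eqref{strain}, both $-\dot s/s$ and $\dot r/r+\mu(r,0)$ equal $2(1-s^2)\nu(r)+O(\delta M)$. Then \eqref{slow} and \eqref{rates} give $\frac d{dt}\log E(r)\ge-C\delta M$. Therefore
\[
\dot B/B+S+(1-\eps)\mu\ge K/\eps-\tfrac32\nu(r)+2\nu(r)-C\delta M\ge M/4.
\]
On the other hand, $|f_2|\lesssim\delta MB$, and $|m_2|\le B$ initially by Lemma~\ref{data}. So $|m_2|\le B$ on $[0,T]$.

\emph{The bound on $m_1$ while $\zeta\le1$.} Let $X(t)$ be the boundary trajectory with $X(0)=x_1(0)$. Suppose that $|\log(x_1/X)|\le\zeta\le1$. Then $r/4\le X\le4r$, and \eqref{shear} and \eqref{damp} give
\[
\Big|\frac d{dt}\log\frac{x_1}X\Big|=|\mu(x)-\mu(X)|\le\frac1{x_1}\int_0^{x_2}|\partial_2u_1(x_1,z)|\,dz+\Big|\int_X^{x_1}(S-\mu)\frac{dz}z\Big|\lesssim\eps M\zeta.
\]
This is smaller than $\dot\zeta$. So $|\log(x_1/X)|\le\zeta$ holds for as long as $\zeta\le1$. With \eqref{hol}, it follows that $|A(x)-A(X,0)|\lesssim\eps M\zeta^{3/4}$. Now let
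\[
B:=w(X)(1+\zeta^{1/4})+E(X)\zeta^{1/4}.
\]
By \eqref{lag}, $\frac d{dt}w(X)=A(X,0)w(X)$. Hence \eqref{rates}, \eqref{zeta}, and \eqref{force} yield
\[
\dot B-A(x)B\ge\big(\tfrac18-C\eps\big)M\zeta^{1/4}\big(w(X)+E(X)\big)\ge|f_1|.
\]
Initially $|m_1|\le w(X)$ by Lemma~\ref{data}. We conclude that $|m_1|\le B\le13E(X)\le15E(r)$.

\emph{The bound on $m_1$ once $\zeta\ge1$.} Now $x_2\ge r/2$, and we evaluate $\nu$, $\chi$, $E$, and $n:=\nu/J=1/(1+Q)$ at $y=x_2$. At the first time with $\zeta\ge1$, which may be $t=0$, we have $|m_1|\le20E$. Put $W:=Ee^{-Ln}$. By \eqref{rates}, \eqref{slow}, and \eqref{alg},
\[
D\log W\ge\frac{L\eps}3(1-n)\nu-CK,\qquad y\partial_y\log W=P-\frac w\nu,
\]
where $\frac{c_0}{120}(1-\chi)^2+Lc_0\eps n\chi\le P\le C$ and $0\le w/\nu\le6\eps$. Along the curve $y=x_2(t)$, the time derivative is $D+\lambda y\partial_y$ with $\lambda:=u_2/x_2+\mu(x_2,0)$. By \eqref{law} and \eqref{strain}, $\nu-CK\le\lambda\le3\nu+CK$. Thus
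\[
\frac d{dt}\log W\ge\nu\Big(\frac{c_0}{120}(1-\chi)^2+L\eps\Big(c_0n\chi+\frac{1-n}3\Big)-18\eps\Big)-CK\ge2\eps\nu-CK.
\]
Indeed, the first term in the large parentheses is at least $20\eps$ if $\chi\le1/2$, and the second is at least $20\eps$ if $\chi\ge1/2$. On the other hand, \eqref{shear} and \eqref{strain} give
\[
A\le2\eps\nu+CK+C\eps M\zeta^{-1/4}.
\]
Let $B:=20e^{L+\kappa}W(2-\zeta^{-1/4})$, so that $B\ge20E$. The terms $CK$ are absorbed by $\dot\kappa=K/\eps$. By \eqref{zeta} and \eqref{force},
\[
\dot B-AB\ge\big(\tfrac1{16}-C\eps\big)M\zeta^{-1/4}B\ge|f_1|.
\]
Hence $|m_1|\le B\le50e^LE(r)=\frac12C_1E(r)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
We first check that the best constants in \eqref{H} depend continuously on time. On a compact subinterval of $[0,T_1)$, the velocity is bounded in $C^{1,3/4}$. By \eqref{lag}, $D\log w$, $D\log I$, and $D\log\nu$ are bounded there, uniformly in $y$. Hence $\log Y$ is bounded and uniformly Lipschitz along trajectories, and $\log E$ is Lipschitz in $(\log y,t)$. Also $|\partial_2u_1|\le[\nabla u]_{3/4}R^{3/4}s^{3/4}$ for $r\le R$. Therefore $m_1/E(r)$ and $m_2/(E(r)s^{3/4})$ solve a linear system along trajectories, with uniformly bounded coefficients and data. This proves the continuity.

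By Lemma~\ref{data}, the bounds \eqref{H} hold with strictly better constants at $t=0$. If they hold on $[0,T]$ with $T<T_1$, then Lemmas~\ref{bdry} and~\ref{interior} give them with strictly better constants on $[0,T]$. So they hold on all of $[0,T_1)$, and \eqref{law} follows from Lemma~\ref{vel}. Every smallness condition on $\eps$ involved only absolute constants, and this determines $\eps_0$.
\end{proof}

\begin{remark}
The momentum equation entered this section only through Lemmas~\ref{unique}, \ref{inertia}, and~\ref{bkm}. The proof therefore also gives blow-up, for the same $\alpha$ and $\rho_0$, in the fractional Stokes-transport system $\partial_t\rho+v\cdot\nabla\rho=0$ on $\Omega$; see \cite{Co23} for this system without a boundary. There $G=0$. Local existence and uniqueness follow from the bound $\nm v_{C^{1,3/4}}\lesssim_\alpha\nm{\partial_1\rho}_\infty+\nm\rho_1+\nm\rho_\infty$ and from the $L^2$ boundedness of $\rho\mapsto v$ on compact sets.
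\end{remark}

\end{document}
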